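\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[ruled,linesnumbered]{algorithm2e}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cR}{\mathcal{R}}

\title{Read-$k$ formula and branching program reconstruction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The reconstruction problem asks for an arithmetic circuit computing a polynomial given as a black box. We solve it in randomised polynomial time, for every fixed $k$, on formulas in which each variable occurs at most $k$ times, and on symbolic determinants whose coefficient matrices have rank at most $k$. To our knowledge the problem was open even for a sum of two read-once formulas. We also reconstruct read-once oblivious branching programs of width $w$ and individual degree $d$ in time $(nd)^{O(\log w)}$, without knowing the order of the $n$ variables. The previous worst-case bound was exponential in $n$. This extends to programs that read each variable a bounded number of times. The algorithms work in every characteristic, and their output is a general circuit.
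\end{abstract}

\section{Introduction}

Reconstruction is the algebraic form of exact learning. One may evaluate an unknown polynomial $f$ from a given class, and one has to write down a circuit for $f$. A formula is \emph{read-$k$} if each variable occurs in it at most $k$ times. Read-once formulas have been known to be reconstructible in randomised polynomial time since the 1990s~\cite{BHH95}, and this was later derandomised~\cite{SV14,MV18}. Identity testing has been extended to sums of read-once formulas~\cite{SV15} and to multilinear read-$k$ formulas~\cite{AMV15}. Reconstruction has not followed: we know of no polynomial-time algorithm even for a sum of two read-once formulas, whatever the form of its output. Recently Aravind \emph{et al.}~\cite{ACGGRS26} solved the problem for read-once determinants.

The situation is similar for read-once oblivious algebraic branching programs (ROABPs). They can be learned in polynomial time if the order of the variables is provided~\cite{BBBKV00,KS06}. Bhargava \emph{et al.}~\cite{BDGT24} asked for a learning algorithm that does not need this order. They showed that an optimal order is NP-hard to find, and so is a constant-factor approximation~\cite{RS25}. For width $w$ and individual degree $d$, their algorithm takes time $2^n\,\mathrm{poly}(d,w)$ in the worst case. On \emph{generic} programs it takes time $n^{O(\log w)}$ if $d$ is constant, and polynomial time if $w=d^{O(1)}$.

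We give randomised algorithms with the following worst-case running times.
\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{lll}
read-$k$ formulas & $2^{O(k\log^2k)}\,n^{O(\log k)}$ & Theorem~\ref{th:readk}\\
read-$k$ determinants & $2^{O(k^2\log^3k)}\,n^{O(\log k)}$ & Theorem~\ref{th:readk}\\
ROABPs, unknown order & $(nd)^{O(\log w)}$ & Theorem~\ref{th:roabp}\\
read-$k$ oblivious programs, unknown order & $(nd)^{O(k^24^k\log w)}$ & Theorem~\ref{th:expr}
\end{tabular}
\end{center}
Nothing is assumed about depth, multilinearity or genericity. The learning is improper: the circuit computes $f$ exactly, but need not belong to the class of $f$. For ROABPs of polynomial width our bound is quasi-polynomial, and we leave open whether it can be made polynomial.

Our use of cuts resembles that in the recognition of NLC-2 graphs by Limouzy, de Montgolfier and Rao~\cite{LMR07}. An NLC expression leaves in the graph a cut across which adjacency depends only on labels. Their algorithm does not search for the expression. It tries a short list of cuts, one of which is known to be good, and lets each cut \emph{induce} the labelling. A similar step appears here for polynomials, where the number of labels becomes the rank of a matrix, as in Nisan's work~\cite{Nisan91}. To keep the list short we only cut small sets of variables. A symmetry argument shows that the labelling induced by a good cut forces the value of $f$ at one corner of a small cube, given the values at the other corners.

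Unlike the cuts of~\cite{LMR07}, ours need not fit together in a decomposition tree. We combine them by moving a Hamming ball of known values, one variable at a time. This device was used by Gopalan \emph{et al.}~\cite{GNSTW16} for Boolean functions of low sensitivity. Related ideas are the local characterisation of read-once formulas~\cite{Volkovich16}, the recovery of a polynomial from an equation on its derivatives~\cite{GKSS22}, and learning from natural proofs~\cite{CIKK16}.

Section~\ref{sec:cuts} presents the algorithm based on cuts. It covers oblivious programs, and is already polynomial on read-$k$ formulas. In Section~\ref{sec:rel} cuts are replaced by arbitrary multilinear relations. This lowers the exponent for formulas and handles determinants. It also shows that limits of read-$k$ determinants have polynomial-size circuits, which was known for $k=1$~\cite{CGGR23}.

\section{Preliminaries}

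Let $\F$ be a field and $[n]=\{1,\ldots,n\}$. Throughout, $f\in\F[x_1,\ldots,x_n]$ has \emph{individual degree} at most $d$, that is, degree at most $d$ in each variable. Logarithms are binary. We assume $n,w\ge2$ and $d\ge1$, and $k\ge2$ in bounds containing $\log k$. The algorithms are given these parameters.

\paragraph{Black boxes and circuits.}
A field operation, or an evaluation of $f$, takes unit time. Random elements are drawn uniformly and independently from a finite set $\Omega\subseteq\F$. A size polynomial in the stated running time will always suffice for $\Omega$. If $\F$ is too small then, as usual, $f$ is evaluated over a finite extension. A circuit for $f$ over this extension gives one over $\F$, by computing coordinates in a basis that contains $1$.

A \emph{circuit} has variables and constants as inputs, and binary gates $+$ and $\times$. To \emph{reconstruct} $f$ is to output a circuit which, with probability at least $2/3$, computes the polynomial $f$. We use three classical results.

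\begin{lemma}[\cite{Schwartz80,Zippel79}]\label{lem:sz}
A non-zero polynomial of total degree at most $\Delta$ vanishes at a random point with probability at most $\Delta/|\Omega|$.
\end{lemma}

\begin{lemma}[\cite{Strassen73}]\label{lem:div}
Let $C$ be a circuit with division gates that computes a polynomial of total degree at most $\Delta$. Given a point at which $C$ can be evaluated without dividing by zero, an equivalent circuit without divisions can be built in time polynomial in $\Delta$ and the size of $C$.
\end{lemma}

\begin{lemma}[\cite{Berkowitz84}]\label{lem:det}
A circuit for the $r\times r$ determinant can be built in time polynomial in~$r$.
\end{lemma}

\paragraph{Read-$k$ classes.}
We consider the following models.
\begin{itemize}
\item A \emph{formula} is a circuit whose graph is a tree. It is \emph{read-$k$} if each variable labels at most $k$ leaves.
\item An \emph{oblivious program of width $w$} is a product of $w\times w$ matrices, each with entries in $\F[x_u]$ for a single variable $x_u$. It computes the $(1,1)$ entry of the product. It is \emph{read-$k$} if each variable is used by at most $k$ matrices, and is an \emph{ROABP} if $k=1$.
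\item A \emph{read-$k$ determinant} is a polynomial $\det(A_0+\sum_u x_uA_u)$, where $A_0,\ldots,A_n$ are square matrices over $\F$, of any size, and $A_1,\ldots,A_n$ have rank at most $k$.
\end{itemize}

\paragraph{Expressions.}
The first two models are cases of a linear analogue of NLC expressions, also called a tree tensor network. A \emph{$w$-expression} is a rooted binary tree in which every node has a vector of $w$ polynomials as its value. The value of a leaf is constant or depends on a single variable. An internal node applies its own bilinear map $\F^w\times\F^w\to\F^w$ to the values of its two children. The expression computes the first coordinate at the root. It is \emph{read-$k$} if each variable is used by at most $k$ leaves.

A read-$k$ oblivious program of width $w$ is a read-$k$ $w^2$-expression, since the matrix product is bilinear. A read-$k$ formula is a read-$k$ $2$-expression: represent $g$ by $(g,1)$, and send the pair $(g,\alpha),(h,\beta)$ to $(g\beta+\alpha h,\alpha\beta)$ or to $(gh,\alpha\beta)$. With the same extra coordinate, a sum of $k$ ROABPs of width $w$, each in its own order, is a read-$k$ $(w^2+1)$-expression.

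\paragraph{Cubes.}
Let $y_1,\ldots,y_n$ be new variables. For $T\subseteq[n]$, let $f_T\in\F[x,y]$ be obtained from $f$ by replacing $x_u$ with $y_u$ for all $u\in T$. The \emph{cube of $f$ at $S\subseteq[n]$} is the family $(f_T)_{T\subseteq S}$. Its members have total degree at most $nd$. If $P$ is a polynomial over $\F$ in indeterminates $z_T$, then $P[f]$ denotes the result of substituting $f_T$ for every $z_T$.

For $R\subseteq[n]$, let $\tau_R$ be the automorphism of the field $\F(x,y)$ that exchanges $x_u$ and $y_u$ for all $u\in R$. Writing $\triangle$ for the symmetric difference, we have
\begin{equation}\label{eq:sym}
\tau_R(f_T)=f_{T\triangle R}.
\end{equation}

\section{Reconstruction of read-$k$ expressions}\label{sec:cuts}

\subsection{From rules to a circuit}

\begin{definition}[Rule]
A \emph{rule} for $S\subseteq[n]$ is a pair $(P,Q)$ of polynomials over $\F$ in the indeterminates $z_T$, $T\subsetneq S$, such that
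\[
Q[f]\ne0\qquad\text{and}\qquad Q[f]\cdot f_S=P[f]\qquad\text{in }\F[x,y].
\]
It has \emph{size} at most $L$ if $P$ and $Q$ have degree at most $L$ and are given by circuits of size at most~$L$.
\end{definition}

In this subsection we fix $s\ge1$ and suppose that a rule $(P_S,Q_S)$ of size at most $L$ is given for every set $S$ of size $s$. (If $s>n$, no rule is needed.)

A \emph{pattern} is a vector $e\in\{0,\ldots,d\}^n$. Its \emph{support} is $\{u:e_u\ne0\}$, and its \emph{weight} is the size of its support. There are at most $(nd+1)^s$ patterns of weight at most $s$. Let $e|_T$ be $e$ with the coordinates outside $T$ set to $0$, and let $e[i\gets j]$ be $e$ with coordinate $i$ set to $j$.

A \emph{grid} is a family of field elements $c_{u,j}$, for $u\in[n]$ and $0\le j\le d$. For $0\le i\le n$ and a pattern $e$ with support in $\{i+1,\ldots,n\}$, let
\[
g_{i,e}=f(x_1,\ldots,x_i,\;c_{i+1,e_{i+1}},\ldots,c_{n,e_n}).
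\]
Thus $g_{0,e}$ is a value of the black box, and $g_{n,0}=f$.

\begin{definition}[Suitable grid]
A grid is \emph{suitable} if
(1) for every $u$, the elements $c_{u,0},\ldots,c_{u,d}$ are distinct, and
(2) for every pattern $e$ of weight $s$, with support $S$, we have $Q_S\big((g_{0,e|_T})_{T\subsetneq S}\big)\ne0$.
\end{definition}

\begin{lemma}\label{lem:grid}
A random grid is unsuitable with probability at most
\[
\big(n(d+1)^2+(nd+1)^s\,Lnd\big)/|\Omega|.
\]
\end{lemma}
\begin{proof}
The first term accounts for condition (1). The element in condition (2) is the value of $Q_S[f]$ at $x_u=c_{u,0}$ ($u\in[n]$) and $y_u=c_{u,e_u}$ ($u\in S$). These coordinates are independent, because $e_u\ne0$ for $u\in S$. The polynomial $Q_S[f]$ is non-zero and has degree at most $Lnd$. Apply Lemma~\ref{lem:sz} to each pattern.
\end{proof}

For a suitable grid, let $\lambda_{u,j}$ be the univariate polynomial of degree $d$ which is $1$ at $c_{u,j}$ and $0$ at $c_{u,j'}$ for $j'\ne j$. In Algorithm~\ref{alg:circuit}, each $G_{i,e}$ is a gate of the circuit under construction. The polynomial it computes is never expanded.

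\begin{algorithm}[ht]
\DontPrintSemicolon
\KwIn{A black box for $f$, and a rule $(P_S,Q_S)$ for every $S$ of size $s$}
\KwOut{A circuit for $f$}
Draw a random grid, and fail if it is not suitable\;
\lForEach{pattern $e$ of weight less than $s$}{$G_{0,e}\gets$ the constant $g_{0,e}$}
\For{$i$ from $1$ to $n$}{
  \ForEach{pattern $e$ of weight $s$, with support $S\subseteq\{i,\ldots,n\}$}{
    $G_{i-1,e}\gets P_S\big((G_{i-1,e|_T})_{T\subsetneq S}\big)\,\big/\,Q_S\big((G_{i-1,e|_T})_{T\subsetneq S}\big)$\nllabel{li:rule}\;
  }
  \ForEach{pattern $e$ of weight less than $s$, with support in $\{i+1,\ldots,n\}$}{
    $G_{i,e}\gets\sum_{j=0}^d\lambda_{i,j}(x_i)\,G_{i-1,e[i\gets j]}$\nllabel{li:interp}\;
  }
}
Remove the divisions from the circuit with output $G_{n,0}$, using the point $(c_{1,0},\ldots,c_{n,0})$\;
\Return{the resulting circuit}
\caption{Construction of a circuit from rules}
\label{alg:circuit}
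\end{algorithm}

\begin{theorem}\label{th:circuit}
Algorithm~\ref{alg:circuit} returns a circuit for $f$ with probability at least $9/10$, in time polynomial in $(nd)^s$ and $L$.
\end{theorem}
\begin{proof}
{\bf Correctness:}
By Lemma~\ref{lem:grid} we can choose $|\Omega|$ so that the grid is suitable with probability at least $9/10$. Suppose it is. We show that $G_{i,e}$ computes $g_{i,e}$, following the order in which the gates are created. This is clear for the constants.

Consider line~\ref{li:rule}. The patterns $e|_T$ with $T\subsetneq S$ have weight less than $s$ and support in $\{i,\ldots,n\}$, so their gates exist. In the identity $Q_S[f]\,f_S=P_S[f]$, substitute $c_{u,0}$ for $x_u$ when $u\ge i$, and $c_{u,e_u}$ for $y_u$ when $u\in S$. Each $f_T$ becomes $g_{i-1,e|_T}$, so
\[
Q_S\big((g_{i-1,e|_T})_{T\subsetneq S}\big)\cdot g_{i-1,e}=P_S\big((g_{i-1,e|_T})_{T\subsetneq S}\big).
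\]
At the point $(c_{1,0},\ldots,c_{n,0})$, the polynomial $g_{i-1,e|_T}$ takes the value $g_{0,e|_T}$. By condition (2) the divisor does not vanish at this point. In particular it is a non-zero polynomial, and the quotient is $g_{i-1,e}$.

Consider line~\ref{li:interp}. The patterns $e[i\gets j]$ have weight at most $s$ and support in $\{i,\ldots,n\}$, so their gates exist. The polynomial $g_{i,e}$ has degree at most $d$ in $x_i$, and becomes $g_{i-1,e[i\gets j]}$ at $x_i=c_{i,j}$. Hence the line is Lagrange's formula for $g_{i,e}$.

It follows that $G_{n,0}$ computes $f$. No divisor vanishes at $(c_{1,0},\ldots,c_{n,0})$, so Lemma~\ref{lem:div} applies with $\Delta=nd$.

{\bf Complexity:}
Testing the grid and creating the constants takes at most $(nd+1)^s$ queries and as many evaluations of rules. Each of the $n$ rounds handles at most $(nd+1)^s$ patterns, and adds $O(L+d^2)$ gates for each. Removing the divisions has polynomial cost.
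\end{proof}

\subsection{The rule induced by a cut}

\begin{definition}[Good cut]
A \emph{cut} in $S\subseteq[n]$ is a pair $(X,Y)$ of disjoint subsets of $S$. Let $Z=S\setminus(X\cup Y)$. The \emph{matrix} of the cut is
\[
M[A,B]=f_{A\cup B\cup Z}\qquad(A\subseteq X,\ B\subseteq Y),
\]
and the \emph{rank} of the cut is the rank of $M$ over $\F(x,y)$. The cut is \emph{good} if its rank is less than both $2^{|X|}$ and $2^{|Y|}$.
\end{definition}

\begin{definition}[Induced labelling]
Let $(X,Y)$ be a cut of rank $r$. A \emph{basis} of the cut is a set $\cA$ of $r$ rows and a set $\cB$ of $r$ columns such that $M[\cA,\cB]$ is invertible. It gives to each $A\subseteq X$ the \emph{label} $l(A)=M[A,\cB]$, a row vector, and to each $B\subseteq Y$ the label $l'(B)=M[\cA,B]$, a column vector. The basis is \emph{proper} if $X\notin\cA$ and $Y\notin\cB$.
\end{definition}

As for the edges across an NLC cut, every entry is determined by two labels:
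\begin{equation}\label{eq:label}
M[A,B]=l(A)\;M[\cA,\cB]^{-1}\;l'(B).
\end{equation}
Indeed, row $A$ is a linear combination of the rows in $\cA$, and the columns in $\cB$ show that its coefficients are $l(A)\,M[\cA,\cB]^{-1}$.

\begin{lemma}\label{lem:proper}
Every good cut has a proper basis.
\end{lemma}
\begin{proof}
The rows are dependent, so there are $\alpha_A\in\F(x,y)$, with some $\alpha_{A_0}\ne0$, such that $\sum_A\alpha_AM[A,B]=0$ for all $B$. Let $R=X\setminus A_0$. Applying $\tau_R$ and using~\eqref{eq:sym}, we get
\[
\sum_{A\subseteq X}\tau_R(\alpha_A)\,M[A\triangle R,B]=0\qquad\text{for all }B\subseteq Y.
\]
Row $X=A_0\triangle R$ has a non-zero coefficient here, so it is a combination of the other rows. In the same way, column $Y$ is a combination of the other columns, and this remains true once row $X$ is deleted. So deleting row $X$ and column $Y$ does not change the rank, and what remains contains a basis.
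\end{proof}

\begin{lemma}\label{lem:cutrule}
From a proper basis of a cut in $S$, a rule for $S$ of size $2^{O(|S|)}$ can be built in time $2^{O(|S|)}$.
\end{lemma}
\begin{proof}
If the rank is $0$, take $(P,Q)=(0,1)$. Otherwise, as $M[X,Y]=f_S$, equation~\eqref{eq:label} gives
\[
\det M[\cA,\cB]\cdot f_S=l(X)\;\operatorname{adj}\big(M[\cA,\cB]\big)\;l'(Y),
\]
where $\operatorname{adj}$ is the adjugate. Since the basis is proper, every entry of $M[\cA,\cB]$, $l(X)$ and $l'(Y)$ is some $f_T$ with $T\subsetneq S$. Replace each such entry by $z_T$. The determinant becomes $Q$ and the right-hand side becomes $P$. We have $Q[f]\ne0$ because $M[\cA,\cB]$ is invertible. Lemma~\ref{lem:det} provides the circuits.
\end{proof}

\begin{algorithm}[ht]
\DontPrintSemicolon
\KwIn{A black box for $f$, and a set $S$ of size $s$}
\KwOut{A rule for $S$, or failure}
Evaluate the cube of $f$ at $S$ on one random point $(x,y)$\;
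\ForEach{cut $(X,Y)$ in $S$}{
  $\widehat M\gets$ the matrix of the cut at this point, and $r\gets$ the rank of $\widehat M$\;
  \If{$\widehat M$ without row $X$ and column $Y$ has rank $r$}{
    Choose an invertible $r\times r$ submatrix $\widehat M[\cA,\cB]$ with $X\notin\cA$ and $Y\notin\cB$\;
    \Return{the rule built from $(\cA,\cB)$ by Lemma~\ref{lem:cutrule}}\;
  }
}
Fail\;
\caption{Search for a rule among the cuts}
\label{alg:cut}
\end{algorithm}

\begin{theorem}\label{th:cuts}
Suppose that $s$ is given and that every set of size $s$ has a good cut. Then $f$ can be reconstructed in time $(nd)^{O(s)}$.
\end{theorem}
\begin{proof}
We run Algorithm~\ref{alg:cut} on every set of size $s$, and then Algorithm~\ref{alg:circuit}.

{\bf Correctness:}
For the analysis, fix a basis of every cut in every such set, and take it proper if the cut is good (Lemma~\ref{lem:proper}). The determinants of these bases are at most $(3n)^s$ non-zero polynomials of degree at most $2^snd$. If $|\Omega|\ge10\,(6n)^snd$, then with probability at least $9/10$ none of them vanishes at the point drawn for its set. Suppose this is the case.

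Evaluation cannot increase a rank, so $r$ is always the true rank of the cut. If $\widehat M[\cA,\cB]$ is invertible, so is $M[\cA,\cB]$. Hence any pair chosen by the algorithm is a proper basis, and the rule returned is valid. The algorithm does not fail, because a good cut passes the test. By Theorem~\ref{th:circuit}, we obtain a circuit for $f$ with probability at least $4/5$.

{\bf Complexity:}
There are at most $n^s$ sets, with $3^s$ cuts each. A cut needs Gaussian elimination on a matrix with at most $2^s$ entries. The rules have size $2^{O(s)}$, so Algorithm~\ref{alg:circuit} takes time $(nd)^{O(s)}$.
\end{proof}

\subsection{Good cuts in programs and expressions}

From now on the hidden program or expression is used only to prove that good cuts exist.

\begin{lemma}\label{lem:rank}
Let $(X,Y)$ be a cut in $S$. Suppose $f=\sum_{j=1}^rp_jq_j$, where no $p_j$ involves a variable indexed by $Y$ and no $q_j$ involves a variable indexed by $X$. Then the cut has rank at most $r$.
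\end{lemma}
\begin{proof}
We have $M[A,B]=\sum_j(p_j)_{A\cup Z}\,(q_j)_{B\cup Z}$.
\end{proof}

\begin{theorem}\label{th:roabp}
A polynomial computed by an ROABP of width $w$, in an unknown order, can be reconstructed in time $(nd)^{O(\log w)}$.
\end{theorem}
\begin{proof}
Let $s=2\lfloor\log w\rfloor+2$ and $|S|=s$. We may assume that the program has a matrix for every variable. Let $X$ be the first half of $S$ in the order of the program, and $Y$ the second half. Split the matrix product just after the last variable of $X$. This writes $f$ as in Lemma~\ref{lem:rank} with $r=w<2^{s/2}$. So $(X,Y)$ is good, and Theorem~\ref{th:cuts} applies.
\end{proof}

\begin{lemma}\label{lem:edges}
Let $f$ be computed by a $w$-expression, and let $(X,Y)$ be a cut in $S$. Suppose that after deleting $m$ edges of the tree, no component uses both a variable indexed by $X$ and a variable indexed by $Y$. Then the cut has rank at most $w^m$.
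\end{lemma}
\begin{proof}
Expand all bilinear maps in coordinates. Then $f$ is a sum over the assignments of an index in $[w]$ to every node, the root having index $1$. Each term is a product with one factor per node. The factor of a leaf is the coordinate of its value given by its index. The factor of an internal node is a constant that depends on its index and on those of its children.

Fix the indices of the lower ends of the deleted edges, in one of $w^m$ ways. Any other index occurs only in the factors of a node and of its parent, which lie in the same component. So the remaining sum is a product of one polynomial per component. Put the components that use a variable of $X$ into $p_j$ and the others into $q_j$, and apply Lemma~\ref{lem:rank}.
\end{proof}

The next lemma adapts to trees an argument from lower bounds for branching programs~\cite{AM88,BJS01}. Its proof is in the appendix.

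\begin{lemma}\label{lem:meander}
Consider a read-$k$ $w$-expression and a set $S$ of size $s=64k^24^k\lceil\log w\rceil$. There are a cut $(X,Y)$ in $S$ and a set of $m$ edges as in Lemma~\ref{lem:edges} such that $|X|,|Y|>m\log w$.
\end{lemma}

This cut is good by Lemma~\ref{lem:edges}. Together with Theorem~\ref{th:cuts} and the translations of Section~2, this proves:

\begin{theorem}\label{th:expr}
A polynomial computed by an unknown read-$k$ $w$-expression can be reconstructed in time $(nd)^{O(k^24^k\log w)}$. The same bound holds for read-$k$ oblivious programs of width $w$, and for sums of $k$ ROABPs of width $w$, in unknown orders.
\end{theorem}

\section{Reconstruction of read-$k$ formulas and determinants}\label{sec:rel}

\subsection{The rule induced by a relation}

The equation behind Lemma~\ref{lem:cutrule} is multilinear in the members of the cube. When the cube is small enough, we can afford to search among all such equations.

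\begin{definition}[Relation]
A \emph{relation} at $S$ is a multilinear polynomial $E$ over $\F$ in the indeterminates $z_T$, $T\subseteq S$, such that $E[f]=0$. The relations at $S$ form a vector space $\cR_S$.
\end{definition}

Every relation can be written uniquely as $E=Q_E\,z_S-P_E$, where $P_E$ and $Q_E$ do not involve $z_S$. The pair $(P_E,Q_E)$ is a rule exactly when $Q_E\notin\cR_S$.

\begin{lemma}\label{lem:relrule}
If $\cR_S\ne\{0\}$, then every basis of $\cR_S$ contains an $E$ such that $(P_E,Q_E)$ is a rule.
\end{lemma}
\begin{proof}
Let $E$ be a non-zero relation of minimum total degree. It is not constant, so it involves some $z_{T_0}$. Let $R=S\setminus T_0$ and rename every $z_T$ as $z_{T\triangle R}$. By~\eqref{eq:sym} the result is again a relation, of the same degree. So we may assume that $E$ involves $z_S$. Then $Q_E$ is non-zero and has smaller degree than $E$, hence $Q_E\notin\cR_S$. The map $E\mapsto Q_E$ is linear, so it cannot send a whole basis of $\cR_S$ into $\cR_S$.
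\end{proof}

\begin{algorithm}[ht]
\DontPrintSemicolon
\KwIn{A black box for $f$, and a set $S$ of size $s$}
\KwOut{A rule for $S$, or failure}
$N\gets2^s$\;
Evaluate the cube of $f$ at $S$ on $2^N$ random points $(x,y)$\;
$\widehat\cR\gets$ the space of multilinear $E$ such that $E[f]$ vanishes on all these points\;
\ForEach{$E$ in a basis of $\widehat\cR$}{
  \lIf{$Q_E\notin\widehat\cR$}{\Return{$(P_E,Q_E)$}}
}
Fail\;
\caption{Search for a rule among the relations}
\label{alg:rel}
\end{algorithm}

\begin{lemma}\label{lem:kernel}
Algorithm~\ref{alg:rel} takes time $2^{O(N)}n$, and $\widehat\cR=\cR_S$ except with probability at most $2^NNnd/|\Omega|$.
\end{lemma}
\begin{proof}
There are $2^N$ multilinear monomials $\mu$, and $\widehat\cR$ is the kernel of the $2^N\times2^N$ matrix of values of the polynomials $\mu[f]$. This gives the running time. Clearly $\cR_S\subseteq\widehat\cR$. Let $h_1,\ldots,h_r$ be a maximal subfamily of the $\mu[f]$ that is linearly independent over $\F$. Then $\dim\cR_S=2^N-r$, so it suffices that the matrix have rank at least $r$.

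For disjoint tuples of indeterminates $\xi_1,\ldots,\xi_r$, the polynomial $\det\big(h_i(\xi_j)\big)$ is non-zero. Indeed, expansion along the last column gives a combination of the $h_i(\xi_r)$ whose coefficients do not involve $\xi_r$ and are non-zero by induction on $r$. This determinant has degree at most $2^NNnd$, and Lemma~\ref{lem:sz} applies to the first $r$ points.
\end{proof}

\begin{theorem}\label{th:rel}
Suppose that $s$ is given and that there is a non-zero relation at every set of size $s$. Then $f$ can be reconstructed in time $2^{O(2^s)}(nd)^{O(s)}$.
\end{theorem}
\begin{proof}
Run Algorithm~\ref{alg:rel} on every set of size $s$, with $|\Omega|\ge10\,n^s2^NNnd$. With probability at least $9/10$ all the spaces $\cR_S$ are computed correctly. By Lemma~\ref{lem:relrule} we then get a rule of size $O(N2^N)$ for each set. Apply Theorem~\ref{th:circuit}.
\end{proof}

\subsection{Relations in formulas and determinants}

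Relations are obtained by counting dimensions, a standard way to find annihilating polynomials (see~\cite{HS80}). We say that the cube of $f$ at $S$ \emph{has $t$ parameters of degree $k$} if there are polynomials $\Phi_T\in\F[a_1,\ldots,a_t]$ of individual degree at most $k$, and a point $\xi\in\F(x,y)^t$, such that $f_T=\Phi_T(\xi)$ for all $T\subseteq S$.

\begin{lemma}\label{lem:count}
Let $|S|=s$. If the cube of $f$ at $S$ has $t$ parameters of degree $k$, and
\begin{equation}\label{eq:count}
2^s>t\log(k2^s+1),
\end{equation}
then there is a non-zero relation at $S$.
\end{lemma}
\begin{proof}
Let $N=2^s$. The $2^N$ products of subfamilies of $(\Phi_T)_{T\subseteq S}$ have individual degree at most $kN$. They lie in a space of dimension $(kN+1)^t<2^N$, so they are linearly dependent over $\F$. Evaluate this dependence at $\xi$.
\end{proof}

For formulas, the parameters are counted as in Kalorkoti's lower bound~\cite{Kalorkoti85}. The proof is in the appendix.

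\begin{lemma}\label{lem:formula}
Let $|S|=s\ge1$, and let $f$ be computed by a formula in which every $x_u$ with $u\in S$ occurs at most $k$ times. Then the cube of $f$ at $S$ has $6ks$ parameters of degree $k$.
\end{lemma}

\begin{lemma}\label{lem:determinant}
Let $|S|=s\ge1$, and let $f$ be a read-$k$ determinant. Then the cube of $f$ at $S$ has $k^2s^2+1$ parameters of degree $1$. Moreover, $f$ has individual degree at most $k$.
\end{lemma}
\begin{proof}
We may assume $f\ne0$, so that $D=A_0+\sum_ux_uA_u$ is invertible over $\F(x)$. Write $A_u=V_uW_u$ over $\F$, where $V_u$ has $k$ columns and $W_u$ has $k$ rows. For $T\subseteq[n]$, let $U_T$ consist of the blocks $(y_u-x_u)V_u$, $u\in T$, side by side, and let $W_T$ consist of the blocks $W_u$, $u\in T$, one above the other. Then
\[
f_T=\det(D+U_TW_T)=\det D\cdot\det\big(I+W_TD^{-1}U_T\big).
\]
For $T\subseteq S$, the last factor is the principal minor of the $ks\times ks$ matrix $I+W_SD^{-1}U_S$ on the blocks indexed by $T$. Take as parameters $\det D$ and the entries of this matrix. For $T=\{u\}$, the same identity shows that $f_{\{u\}}$ has degree at most $k$ in $y_u$.
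\end{proof}

\begin{theorem}\label{th:readk}
Read-$k$ formulas can be reconstructed in time $2^{O(k\log^2k)}\,n^{O(\log k)}$, and read-$k$ determinants in time $2^{O(k^2\log^3k)}\,n^{O(\log k)}$. In particular, for fixed $k$, sums of $k$ read-once formulas can be reconstructed in polynomial time.
\end{theorem}
\begin{proof}
In both cases we can take $d=k$. Let $s$ be the least positive integer satisfying~\eqref{eq:count}, with $t=6ks$ for formulas and $t=k^2s^2+1$ for determinants. For $s\ge\log k$, the right-hand side of~\eqref{eq:count} is $O(ks^2)$ and $O(k^2s^3)$ respectively. Hence $2^s=O(k\log^2k)$ in the first case and $2^s=O(k^2\log^3k)$ in the second, and $s=O(\log k)$ in both. By Lemmas~\ref{lem:count}, \ref{lem:formula} and~\ref{lem:determinant}, there is a non-zero relation at every set of size $s$. Theorem~\ref{th:rel} gives the bounds.
\end{proof}

\subsection{General formulas and limits}

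With no restriction on occurrences, the method still takes subexponential time on formulas of size $n^{2-\varepsilon}$.

\begin{corollary}
A polynomial computed by a formula with at most $m$ leaves can be reconstructed in time $2^{O(\sqrt m\,\log^2(nm))}$.
\end{corollary}
\begin{proof}
Let $k=\lceil\sqrt m\,\rceil+1$ and $d=m$, and choose $s$ as for read-$k$ formulas. Run Algorithm~\ref{alg:rel} on all sets of size $s$, and keep the rules that are found. As before, with probability at least $9/10$ all the spaces of relations are computed correctly, and then all these rules are valid.

Fewer than $k$ variables occur more than $k$ times. So every set $S'$ of size $s+k$ has a subset $S$ of size $s$ to which Lemma~\ref{lem:formula} applies, and at least one subset of $S'$ has received a rule. Applying $\tau_{S'\setminus S}$ shows that a rule for $S$ becomes a rule for $S'$ when each $z_T$ is renamed $z_{T\cup(S'\setminus S)}$. We use Theorem~\ref{th:circuit} with $s+k$ in place of $s$. The total time is $2^{O(k\log^2k)}(nm)^{O(k)}$.
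\end{proof}

Finally, call $f$ a \emph{limit} of read-$k$ determinants (or formulas) if it lies in their Zariski closure, in the space of $n$-variate polynomials of individual degree at most $k$.

\begin{corollary}
The bounds of Theorem~\ref{th:readk} also hold for limits. In particular, for fixed $k$, every limit of read-$k$ determinants or formulas has a circuit of size polynomial in $n$.
\end{corollary}
\begin{proof}
There is a non-zero relation at $S$ exactly when the polynomials $\mu[f]$, for $\mu$ a multilinear monomial, are linearly dependent. This is expressed by the vanishing of minors whose entries are polynomials in the coefficients of $f$. So the hypothesis of Theorem~\ref{th:rel} passes to the closure.
\end{proof}

\newpage
\section*{Appendix}
\renewcommand{\thesection}{A}
\setcounter{subsection}{0}

\subsection{Proof of Lemma~\ref{lem:meander}}
\begin{quote}
Consider a read-$k$ $w$-expression and a set $S$ of size $s=64k^24^k\lceil\log w\rceil$. There are a cut $(X,Y)$ in $S$ and a set of $m$ edges as in Lemma~\ref{lem:edges} such that $|X|,|Y|>m\log w$.
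\end{quote}
\begin{proof}
Let $b=4k2^k\lceil\log w\rceil$, so that $s=16k2^kb$. Mark the leaves that use a variable indexed by $S$. There are at most $ks$ of them.

While the component of the root has more than $b$ marked leaves, choose in it a lowest node whose subtree, within this component, has more than $b/2$ marked leaves. The subtree of each child has at most $b/2$, so that of the chosen node has at most $b$. Hence the node is not the root, and we delete the edge above it. At the end every component has at most $b$ marked leaves, and the number of deleted edges is
\[
m\le 2ks/b=32k^22^k.
\]

For $u\in S$, let $C(u)$ be the set of components that use $x_u$. If there is none, let $C(u)$ consist of one new dummy component. Then $1\le|C(u)|\le k$, and each component belongs to at most $b$ of the sets $C(u)$. Colour the components red or blue, uniformly and independently. Let $X$ be the set of $u\in S$ such that all of $C(u)$ is red, and $Y$ the set of those such that all of $C(u)$ is blue. These sets are disjoint, and no component uses variables of both.

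Let $\eta$ be the expectation of $|X|$. We have $\eta\ge s2^{-k}=16kb$. The events $u\in X$ and $v\in X$ are independent unless $C(u)$ meets $C(v)$. For given $u$ this happens for at most $kb$ indices $v$, including $u$ itself, and then the covariance is at most $\Pr[u\in X]$. So the variance of $|X|$ is at most $kb\eta$, and Chebyshev's inequality gives
\[
\Pr\big[\,|X|\le\eta/2\,\big]\le 4kb/\eta\le1/4.
\]
The same holds for $Y$. Hence for some colouring both sets have size greater than
\[
\eta/2\ge8kb=32k^22^k\lceil\log w\rceil\ge m\log w.\qedhere
\]
\end{proof}

\subsection{Proof of Lemma~\ref{lem:formula}}
\begin{quote}
Let $|S|=s\ge1$, and let $f$ be computed by a formula in which every $x_u$ with $u\in S$ occurs at most $k$ times. Then the cube of $f$ at $S$ has $6ks$ parameters of degree $k$.
\end{quote}
\begin{proof}
Let $K=\F[x_u:u\notin S]$, and mark the leaves labelled by a variable indexed by $S$. If no leaf is marked, then all the $f_T$ are equal and one parameter suffices.

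Let $\varphi$ be a subformula with $j\ge1$ marked leaves. We claim that there is a formula $\Phi=a\Psi+a'$, in the variables $x_u$ ($u\in S$) and in $4j-2$ new indeterminates that include $a$ and $a'$, such that:
\begin{itemize}
\item each new indeterminate occurs once in $\Phi$, and each $x_u$ ($u\in S$) as often as in $\varphi$;
\item for some values in $K$ of the new indeterminates, $\Phi$ computes the same polynomial as $\varphi$.
\end{itemize}
We use induction on $\varphi$. For a leaf $x_u$, take $ax_u+a'$ with the values $1$ and $0$. Now let $\varphi=\varphi_1\circ\varphi_2$, where $\circ$ is $+$ or $\times$.

Suppose that one side, say $\varphi_2$, has no marked leaf. It then computes some $\gamma\in K$. Keep the formula obtained for $\varphi_1$, and change the values $(\alpha,\alpha')$ of $(a,a')$ to $(\alpha,\alpha'+\gamma)$ for a sum, or to $(\gamma\alpha,\gamma\alpha')$ for a product.

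Otherwise the two sides have $j_1,j_2\ge1$ marked leaves. Take their formulas $\Phi_1$ and $\Phi_2$ on disjoint sets of new indeterminates, and let $\Phi=a(\Phi_1\circ\Phi_2)+a'$, with the values $1$ and $0$. This uses $(4j_1-2)+(4j_2-2)+2=4j-2$ new indeterminates, and the claim follows.

For the whole formula we have $j\le ks$. Let $\Phi_T$ be $\Phi$ with $x_u$ replaced by $y_u$ for $u\in T$. The values chosen in $K$ are not affected by this replacement, so they turn $\Phi_T$ into $f_T$ for every $T\subseteq S$. The parameters are the new indeterminates together with the $x_u$ and $y_u$ for $u\in S$. There are at most $4ks+2s\le6ks$ of them. Each occurs at most $k$ times in the formula $\Phi_T$, and so has degree at most $k$ in it.
\end{proof}

\end{document}
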